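\documentclass[reqno]{amsart}
\usepackage[margin=1.3in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[hidelinks]{hyperref}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\newcommand{\R}{\mathcal R}
\newcommand{\B}{\mathcal B}
\newcommand{\bN}{\mathbb N}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\EL}{\mathrm{EL}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\tp}{\mathsf T}

\begin{document}
\title[Approximate embeddings of II$_1$ factors]{Uniqueness for approximate embeddings of type II$_1$ factors}
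\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\N$ be a II$_1$ factor. We determine which closed convex constraints on the traces of projections are satisfied exactly by all sufficiently good norm approximate embeddings of $\N$ into finite factors. In particular, the trace of a projection is preserved exactly if and only if it is a computable real number. There are two applications. Firstly, approximate embeddings of $\N$ are unique on a separable nuclear subalgebra $A$ satisfying the universal coefficient theorem if and only if the trace takes only computable values on $K_0(A)$. Secondly, the method shows that the $K_0$-class of $p\otimes q$ in a spatial tensor product of II$_1$ factors depends only on $\tau(p)\tau(q)$. As a result, completely positive approximate embeddings are unique on every such subalgebra.

The main new ingredient is a quotient $L$ of the $C^*$-algebra of a property (T) group with $L\cong\mathbb C\oplus M_8(L)$. Its Kazhdan projections allow a counter machine to be run inside an approximate embedding without any accumulation of error.
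\end{abstract}

\section*{Introduction}

\subsection*{Uniqueness of approximate embeddings}
Projections in a II$_1$ factor are classified by a single real number, their trace. By Connes' theorem (\cite{Connes}), the trace also classifies maps from a nuclear $C^*$-algebra into a finite factor up to small errors in the $2$-norm, even when the maps are only approximately multiplicative. In the operator norm there are further obstructions. Voiculescu's almost commuting unitaries (\cite{Voiculescu}) are the best known example, and they are detected by $K_0$. Building on work of Schafhauser (\cite{Schafhauser}), Hua and White showed that $K$-theory is the only further obstruction in the presence of the universal coefficient theorem (UCT).

\begin{theorem*}[Hua--White, {\cite[Theorem B]{HW}}]
Let $A$ be a separable, unital, exact $C^*$-algebra with the UCT, and let $\M_\omega$ be the norm ultraproduct of a sequence of finite factors. Two unital, full, nuclear $^*$-homomorphisms $A\to\M_\omega$ are unitarily equivalent provided they agree on the trace, on $K_0$, and on $K_0(\,\cdot\,;\bZ/n\bZ)$ for every $n\geq2$.
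\end{theorem*}

The hypothesis on $K_0$ concerns infinitesimals. A projection in $\M_\omega$ has a dimension in the ultrapower $\bR^\omega$, and the trace records only its standard part. For nuclear domains this information is very flexible. For example, if $A$ has the UCT and a faithful trace, then it has approximate embeddings into matrices (\cite{TWW}), in which every projection has rational trace.

For genuine maps into a II$_1$ factor the $K$-theoretic hypotheses disappear, and such maps extend to the weak closure of $A$. This suggests asking whether the hypotheses also disappear for approximate maps which are defined on a whole II$_1$ factor containing $A$. For the hyperfinite factor $\R$, one is asking how much of the uniqueness of embeddings into tracial ultraproducts survives in norm. This paper gives the answer on nuclear subalgebras with the UCT.

Let $\N$ be a II$_1$ factor, $G\subset\N$ a finite set and $\delta>0$. A \emph{$(G,\delta)$-approximate morphism} is a unital, linear, $^*$-preserving map $\phi$ from $\N$ into a finite factor such that
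\begin{equation}\label{eq:approx}
\|\phi(x)\|<\|x\|+\delta\quad\text{and}\quad\|\phi(xy)-\phi(x)\phi(y)\|<\delta,\qquad x,y\in G.
\end{equation}
A statement holds for \emph{sufficiently good} approximate morphisms if there is a pair $(G,\delta)$ such that it holds for all $(G,\delta)$-approximate morphisms, whatever their codomain. Recall that a real number is \emph{computable} if some algorithm approximates it by rationals to any prescribed accuracy.

\begin{mainthm}\label{thmA}
Let $\N$ be a II$_1$ factor, and let $1\in A\subset\N$ be a separable nuclear $C^*$-subalgebra satisfying the UCT. The following are equivalent.
\begin{enumerate}[(i)]
\item For every finite set $F\subset A$ and $\epsilon>0$, any two sufficiently good approximate morphisms $\phi,\psi\colon\N\to\M$ admit a unitary $u\in\M$ with
\[
\|u\phi(a)u^*-\psi(a)\|<\epsilon,\qquad a\in F.
\]
\item Every number in $\tau_*(K_0(A))\subset\bR$ is computable.
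\end{enumerate}
If only completely positive approximate morphisms are allowed, then (i) holds for every such $A$.
\end{mainthm}

For instance, the trace on the irrational rotation algebra $A_\theta\subset\R$ has range $\bZ+\theta\bZ$ on $K_0$ (\cite{PV,Rieffel}). So approximate embeddings of $\R$ are unique on $A_\theta$ precisely when $\theta$ is computable.

The UCT enters Theorem \ref{thmA} only through the Hua--White theorem. We have not been able to remove it, and this paper does not settle the UCT problem. The remaining results do not use the UCT.

\subsection*{Traces forced by approximate relations}
Suppose that $p\in G$ is a projection and $\delta<1/4$. If $\phi$ satisfies \eqref{eq:approx}, then $1/2$ is not in the spectrum of $\phi(p)$, and we set
\[
\dim_\phi(p)=\tau\big(\chi_{(1/2,\infty)}(\phi(p))\big).
\]
Dixmier averaging shows that $\dim_\phi(p)$ is close to $\tau(p)$ when $\phi$ is good. Our concern is with constraints that hold with no error at all. The evident ones come from comparing direct sums of projections, and give finitely many linear inequalities with integer coefficients. The first sign that there are others was the following result, which answered a question of Brown.

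\begin{theorem*}[Ozawa, \cite{Ozawa}]
The hyperfinite II$_1$ factor is not quasidiagonal.
\end{theorem*}

Call $C\subset[0,1]^k$ an \emph{effective convex set} if there is a computable sequence $(\ell_j)_j$ of affine functions with integer coefficients such that
\begin{equation}\label{eq:effective}
C=\{x\in[0,1]^k:\ell_j(x)\geq0\text{ for all }j\}.
\end{equation}
Our main result says that these sets account for all the exact closed convex constraints.

\begin{mainthm}\label{thmB}
Let $p_1,\dots,p_k$ be projections in a II$_1$ factor $\N$, put $\theta=(\tau(p_1),\dots,\tau(p_k))$, and let $C\subset[0,1]^k$ be closed and convex. The following are equivalent.
\begin{enumerate}[(i)]
\item Every sufficiently good approximate morphism $\phi$ on $\N$ has
\[
(\dim_\phi(p_1),\dots,\dim_\phi(p_k))\in C.
\]
\item There is an effective convex set $C'$ with $\theta\in C'\subset C$.
\end{enumerate}
\end{mainthm}

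A singleton $\{\theta\}\subset[0,1]$ is effective exactly when $\theta$ is computable, since in one variable the finite intersections in \eqref{eq:effective} are intervals with rational endpoints. This gives the following special case.

\begin{maincor}\label{corC}
Let $p$ be a projection in a II$_1$ factor. Then $\dim_\phi(p)=\tau(p)$ for all sufficiently good approximate morphisms $\phi$ if and only if $\tau(p)$ is computable.
\end{maincor}

Thus finitely many strict norm inequalities, which can be solved in $\R$, force a projection to have trace exactly $1/\pi$. No solution can lie in a matrix algebra, so Corollary \ref{corC} recovers Ozawa's theorem, and does so with no assumption of complete positivity. The form of Theorem \ref{thmB} is reminiscent of Hochman and Meyerovitch's recursion theoretic description of the entropies of multidimensional shifts of finite type (\cite{HM}).

\subsection*{Tensor products}
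Complete positivity amounts to infinitely many conditions, and it forces every real number. This follows from a computation in the spatial tensor product. For II$_1$ factors $\M$ and $\N$, identify both $K_0$-groups with $\bR$, and write $x\times y$ for the external product.

\begin{mainthm}\label{thmD}
Let $\M$ and $\N$ be II$_1$ factors. Then $x\times y=1\times xy$ in $K_0(\M\otimes_{\min}\N)$ for all $x,y\in\bR$. In $K_0(\M\otimes_{\max}\N)$, the identity $x\times1=1\times x$ fails whenever $x$ is not computable.
\end{mainthm}

So the K\"unneth map $\bR\otimes_{\bZ}\bR\to K_0(\M\otimes_{\min}\N)$ factors through multiplication, and in particular is far from injective.

\subsection*{Kazhdan projections and counter machines}
The use of property (T) to produce unexpected projections in tensor products goes back to Skandalis and Wassermann (\cite{Skandalis,Wassermann}). Given inequivalent finite dimensional irreducible representations $\pi_n$ of a Kazhdan group, the Kazhdan projection is non-zero on $\pi_m\otimes\overline{\pi_n}$ exactly when $m=n$. Bunke and Duenzinger use this to produce a $K_0$-class outside the range of a K\"unneth map (\cite[Proposition 7.5]{BD}), and Farah uses Kazhdan projections to constrain Fredholm indices (\cite{Farah}). The closest precursor to our argument is Ozawa's. He places the $\pi_n$ in $\R$ with geometrically decreasing multiplicities and shifts the $n$th piece of the Kazhdan projection onto the next. We take both of these ideas from \cite{Ozawa}.

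Ozawa's shift is constructed in a spatial tensor product. To deal with arbitrary approximate morphisms we need a shift which exists for algebraic reasons. We obtain it by building a Kazhdan group whose representations satisfy a recursion: the algebra $L$ generated by $\bigoplus_n\pi_n$ is isomorphic to $\mathbb C\oplus M_8(L)$. The $K_0$-classes of the Kazhdan projection then attach to an approximate morphism a multiplicity for each $\pi_n$. These multiplicities transform exactly under $n\mapsto n\pm1$, for all $n$ at once, and the case $n=0$ can be singled out. These are the three operations of a counter machine.

\subsection*{Structure of the paper}
Section \ref{sec:prelim} collects background on ultraproducts, property (T) and counter machines. The algebra $L$ is constructed in Section \ref{sec:algebra}, and the multiplicities in Section \ref{sec:mult}. Section \ref{sec:force} proves Theorem \ref{thmB}, and Section \ref{sec:tensor} proves Theorem \ref{thmD}. Theorem \ref{thmA} is deduced in Section \ref{sec:unique}.

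\section{Preliminaries}\label{sec:prelim}

Throughout, $\bN=\{0,1,2,\dots\}$. Matrix algebras count as finite factors, $\tau$ denotes the tracial state of a finite factor, and $\Tr$ is the unnormalised trace on matrices.

\subsection{Ultraproducts}
Let $\omega$ be an ultrafilter on a set $I$. We write $\prod_\omega B_i$ for the norm ultraproduct of unital $C^*$-algebras $B_i$, and $X^\omega$ for the set theoretic ultrapower of a set $X$. Projections and unitaries in $\prod_\omega B_i$ lift to projections and unitaries. If two projections are equivalent, then their lifts are equivalent for $\omega$-many $i$.

For finite factors $\M_i$, the traces therefore give an additive map $K_0(\prod_\omega\M_i)\to\bR^\omega$. A unital $^*$-homomorphism $\phi$ from a II$_1$ factor $\N$ to $\prod_\omega\M_i$ then induces an additive map
\[
\phi_*\colon\bR=K_0(\N)\to\bR^\omega,\qquad\phi_*(1)=1.
\]

We will repeatedly use the following construction. Let $I$ be the directed set of pairs $i=(G,\delta)$, and let $\omega$ contain every tail of $I$. Given an $i$-approximate morphism $\phi_i\colon\N\to\M_i$ for each $i$ in some tail, the formula $\phi(x)=(\phi_i(x))_i$ defines a unital $^*$-homomorphism $\N\to\prod_\omega\M_i$. We call it the \emph{limit} of the $\phi_i$. For a projection $p\in\N$ it satisfies
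\begin{equation}\label{eq:limit}
\phi_*(\tau(p))=(\dim_{\phi_i}(p))_i .
\end{equation}

\subsection{Property (T)}
A countable group $\Gamma$ with property (T) has a \emph{Kazhdan projection} in its full $C^*$-algebra. In every unitary representation this acts as the projection onto the invariant vectors (\cite{AW}).

For a unital ring $\Lambda$, let $\EL_m(\Lambda)$ be the group generated by the elementary matrices $e_{ij}(\lambda)$. We need two published results.

\begin{thm}[Ershov--Jaikin-Zapirain \cite{EJZ}; Kassabov \cite{Kassabov}]\label{thm:EJZ}
Let $\Lambda$ be a finitely generated unital associative ring. Then $\EL_3(\Lambda)$ has property (T), and the pair $(\Lambda^2\rtimes\EL_2(\Lambda),\Lambda^2)$ has relative property (T).
\end{thm}

We combine these by Shalom's bounded generation argument (\cite{Shalom}). Suppose that $\Gamma$ is a product of finitely many subgroups, each of which either has property (T), or is a normal subgroup with relative property (T) in some subgroup of $\Gamma$. A unit vector which is sufficiently invariant under a suitable finite subset of $\Gamma$ is then moved very little by every element of each of these subgroups. It is therefore moved very little by every element of $\Gamma$, and so is close to an invariant vector. Hence $\Gamma$ has property (T).

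As $\Lambda^3$ is the product of two coordinate copies of $\Lambda^2$, this shows that $\Lambda^3\rtimes\EL_3(\Lambda)$ has property (T).

\subsection{Counter machines}
For $1\leq j\leq r$, let $1_j\in\bN^r$ be the $j$th unit vector, and put $|n|=n_1+\dots+n_r$. Define operators on real functions on $\bN^r$ by
\[
(S_jf)(n)=f(n+1_j),\quad
(T_jf)(n)=\begin{cases}f(n-1_j),&n_j>0,\\0,&n_j=0,\end{cases}\quad
(E_jf)(n)=\begin{cases}0,&n_j>0,\\f(n),&n_j=0.\end{cases}
\]
They satisfy
\begin{equation}\label{eq:toeplitz}
S_jT_j=\id,\qquad S_jE_j=0,\qquad E_j+T_jS_j=\id.
\end{equation}

A \emph{counter machine} has a finite set $Q$ of states, an initial state $q_0$, and configuration space $\Omega=Q\times\bN^r$. Each state $q$ carries an instruction of one of two kinds, which determines the successor $c^+$ of $c=(q,n)$:
\begin{enumerate}[(a)]
\item $c^+=(q',n+1_j)$;
\item $c^+=(q',n-1_j)$ if $n_j>0$, and $c^+=(q'',n)$ if $n_j=0$.
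\end{enumerate}
Here $j,q',q''$ depend only on $q$. The \emph{run} is the sequence of successive configurations starting from $c_0=(q_0,0)$.

Regard a function $f$ on $\Omega$ as a family $(f_q)_{q\in Q}$ of functions on $\bN^r$, and put $f^+(c)=f(c^+)$. In the two cases above,
\begin{equation}\label{eq:successor}
(f^+)_q=S_jf_{q'}\qquad\text{and}\qquad(f^+)_q=T_jf_{q'}+E_jf_{q''}
\end{equation}
respectively.

Counter machines can simulate Turing machines (\cite{Minsky}). We use this in the following form. For every computable infinite word over a finite alphabet, there is a counter machine, some of whose states are labelled by letters, such that the labels met along the run spell out that word.

\section{A self-similar algebra with a Kazhdan projection}\label{sec:algebra}

\subsection{The group}
For $n\in\bN$, let $V_n=\mathbb F_2^n$ with its standard basis and bilinear form. Let $t_n$ be the truncated forward shift on $V_n$, and let $s_n$ be its transpose. Let $\Lambda$ be the unital subring of $\prod_n\mathrm{End}(V_n)$ generated by $t=(t_n)_n$ and $s=(s_n)_n$. It is closed under the transpose $\lambda\mapsto\lambda^\tp$.

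Let $\varepsilon=(\varepsilon_n)_n$, where $\varepsilon_n$ is the first basis vector of $V_n$ and $\varepsilon_0=0$. Put $W=(\Lambda\varepsilon)^3\subset\prod_nV_n^3$. For $y\in\Lambda\varepsilon$, write $y^{(i)}\in W$ for the triple with $y$ in position $i$ and zero elsewhere.

Set $H_n=\ell^2(V_n^3)$, which has dimension $8^n$, and $\Pi=\prod_n\B(H_n)$. For $v\in W$ and $g\in\EL_3(\Lambda)$, define real orthogonal elements of $\Pi$ by
\[
X(v)\delta_x=\delta_{x+v_n},\qquad Z(v)\delta_x=(-1)^{\langle v_n,x\rangle}\delta_x,\qquad U(g)\delta_x=\delta_{g_nx},\qquad x\in V_n^3.
\]
Let $\Gamma$ be the group that they generate. We have
\begin{equation}\label{eq:covariance}
U(g)X(v)U(g)^*=X(gv),\qquad U(g)Z(v)U(g)^*=Z((g^{-1})^\tp v),
\end{equation}
where $g\mapsto(g^{-1})^\tp$ is an automorphism of $\EL_3(\Lambda)$.

The group $\EL_3(\Lambda)$ is generated by the $e_{ij}(\lambda)$ with $\lambda\in\{1,t,s\}$. As a module over it, $W$ is generated by the $\varepsilon^{(i)}$. So $\Gamma$ is generated by
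\[
X_i=X(\varepsilon^{(i)}),\qquad Z_i=Z(\varepsilon^{(i)}),\qquad U_{ij}(\lambda)=U(e_{ij}(\lambda)),\quad\lambda\in\{1,t,s\}.
\]

\begin{lem}\label{lem:T}
The group $\Gamma$ has property (T).
\end{lem}

\begin{proof}
By \eqref{eq:covariance}, both $\Gamma_X=X(W)U(\EL_3(\Lambda))$ and $\Gamma_Z=Z(W)U(\EL_3(\Lambda))$ are quotients of $\Lambda^3\rtimes\EL_3(\Lambda)$. Hence both have property (T).

Take $v=(\lambda_i\varepsilon)_i$ and $v'=(\lambda_i'\varepsilon)_i$ in $W$. The commutator of $X(v)$ and $Z(v')$ is the sequence of scalars
\[
\zeta(\lambda)=\big((-1)^{\langle\varepsilon_n,\lambda_n\varepsilon_n\rangle}\big)_n,\qquad\text{where }\lambda=\sum_{i=1}^3(\lambda_i')^\tp\lambda_i\in\Lambda,
\]
and $\lambda_n$ in the exponent denotes the $n$th coordinate of $\lambda$. The elements $\zeta(\lambda)$, for $\lambda\in\Lambda$, form a central subgroup. Each is a single commutator, namely that of $X((\lambda\varepsilon)^{(1)})$ and $Z_1$.

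Every element of $\Gamma$ has the form $\zeta(\lambda)Z(v')X(v)U(g)$. Thus $\Gamma$ is a product of finitely many copies of $\Gamma_X$ and $\Gamma_Z$, and bounded generation applies.
\end{proof}

\subsection{The recursion}
Let $L\subset\Pi$ be the closed linear span of $\Gamma$. It is a unital $C^*$-algebra. It is closed under the transpose, as $g^\tp=g^{-1}$ for $g\in\Gamma$.

Splitting off the first coordinate gives $V_{n+1}=\mathbb F_2\oplus V_n$, and hence $H_{n+1}=\ell^2(\mathbb F_2^3)\otimes H_n$. Discarding the summand $\B(H_0)=\mathbb C$ therefore defines a normal surjection
\[
\sigma\colon\Pi\to M_8\otimes\Pi
\]
which commutes with the transpose. Let $e\in\Pi$ be the unit of $\B(H_0)$, so that $\ker\sigma=\mathbb Ce$.

\begin{prop}\label{prop:recursion}
We have $e\in L$ and $\sigma(L)=M_8\otimes L$. In particular $L\cong\mathbb C\oplus M_8(L)$.
\end{prop}

\begin{proof}
The operators $X_1$ and $Z_1$ equal $1$ on $H_0$ and anticommute on every other $H_n$. So $e=(1+X_1Z_1X_1Z_1)/2\in L$.

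We have $\sigma(X_i)=x_i\otimes1$ and $\sigma(Z_i)=z_i\otimes1$, where $x_i,z_i$ are the Pauli matrices on the three tensor factors of $\ell^2(\mathbb F_2^3)$. These generate $M_8$.

For $(a,y)\in\mathbb F_2\oplus V_n$,
\[
t_{n+1}(a,y)=(0,a\varepsilon_n+t_ny),\qquad s_{n+1}(a,y)=(\langle\varepsilon_n,y\rangle,s_ny).
\]
The matrix $e_{ij}(\lambda)$ adds $\lambda$ times the $j$th component to the $i$th. It follows that
\begin{equation}\label{eq:recursion}
\begin{aligned}
\sigma(U_{ij}(1))&=(c_{ij}\otimes1)\,(1\otimes U_{ij}(1)),\\
\sigma(U_{ij}(t))&=\Big(\tfrac{1+z_j}2\otimes1+\tfrac{1-z_j}2\otimes X_i\Big)\,(1\otimes U_{ij}(t)),\\
\sigma(U_{ij}(s))&=\Big(1\otimes\tfrac{1+Z_j}2+x_i\otimes\tfrac{1-Z_j}2\Big)\,(1\otimes U_{ij}(s)),
\end{aligned}
\end{equation}
where $c_{ij}\in M_8$ is a permutation matrix. Hence $\sigma(L)\subset M_8\otimes L$.

Conversely, $\sigma(L)$ contains $M_8\otimes1$. As $t_{n+1}\varepsilon_{n+1}=(0,\varepsilon_n)$, it also contains
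\[
\sigma\big(X((t\varepsilon)^{(i)})\big)=1\otimes X_i\quad\text{and}\quad\sigma\big(Z((t\varepsilon)^{(i)})\big)=1\otimes Z_i.
\]
So the first factor on the right of each line of \eqref{eq:recursion} is a unitary in $\sigma(L)$. Therefore $1\otimes U_{ij}(\lambda)\in\sigma(L)$ for $\lambda\in\{1,t,s\}$, and $\sigma(L)\supset1\otimes L$.
\end{proof}

By induction, the unit $e^{(n)}$ of $\B(H_n)$ lies in $L$ for every $n$.

\subsection{Several counters}
Fix $r\geq1$. For $n\in\bN^r$, put $H_n=H_{n_1}\otimes\dots\otimes H_{n_r}$, and let $\Pi_r=\prod_{n\in\bN^r}\B(H_n)$. Let $L_r\subset\Pi_r$ be the closed span of the Kazhdan group $\Gamma^r$.

Applying Proposition \ref{prop:recursion} in the $j$th tensor factor gives two things. The central projection $e_j$ supported on $\{n:n_j=0\}$ lies in $L_r$. Also, the normal surjection $\sigma_j\colon\Pi_r\to M_8\otimes\Pi_r$, which has kernel $e_j\Pi_r$, maps $L_r$ onto $M_8\otimes L_r$.

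Let $P\in L_r\otimes_{\max}L_r$ be the image of the Kazhdan projection of $\Gamma^r$ under $g\mapsto g\otimes g$. In any unital representation of $L_r\otimes_{\max}L_r$, the range of $P$ consists of the vectors $\xi$ with $(g\otimes1)\xi=(1\otimes g^\tp)\xi$ for all $g\in\Gamma^r$. Equivalently,
\begin{equation}\label{eq:central}
(x\otimes1)\xi=(1\otimes x^\tp)\xi,\qquad x\in L_r.
\end{equation}
This description does not mention the group, which is what makes the next lemma possible. Let $p_8\in M_8\otimes M_8$ be the rank one projection onto the span of $\sum_a\delta_a\otimes\delta_a$.

\begin{lem}\label{lem:P}
Let $1\leq j\leq r$, and let $\chi$ be the character of $L_r$ given by the summand $n=0$.
\begin{enumerate}[(i)]
\item $(e_j\otimes1)P=(1\otimes e_j)P$.
\item $(\sigma_j\otimes\sigma_j)(P)=p_8\otimes P$, after reordering the tensor factors.
\item $(\id\otimes\chi)(P)=e_1\cdots e_r$.
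\end{enumerate}
\end{lem}

\begin{proof}
Part (i) follows from \eqref{eq:central}, as $e_j^\tp=e_j$.

For (ii), take a faithful unital representation of $(M_8\otimes L_r)\otimes_{\max}(M_8\otimes L_r)$. The map $\sigma_j$ is onto and commutes with the transpose. So the range of $(\sigma_j\otimes\sigma_j)(P)$ consists of the vectors satisfying \eqref{eq:central} for all $x\in M_8\otimes L_r$. Those satisfying it for $x\in M_8\otimes1$ form the range of $p_8\otimes1$. Those satisfying it for $x\in1\otimes L_r$ form the range of $1\otimes P$. These two projections commute, which proves (ii).

For (iii), in a faithful unital representation of $L_r$ the range of $(\id\otimes\chi)(P)$ consists of the vectors with $x\xi=\chi(x)\xi$ for all $x\in L_r$. This is the range of $e_1\cdots e_r$.
\end{proof}

\section{Multiplicities}\label{sec:mult}

\subsection{A pairing in $K$-theory}
By a \emph{representation of $L_r$ over} a unital $C^*$-algebra $B$ we mean a $^*$-homomorphism $\alpha\colon L_r\to M_k(B)$, not necessarily unital. Two representations $\alpha,\alpha'$ are \emph{equivalent} if there is a rectangular matrix $v$ over $B$ with $v^*v=\alpha(1)$ and $v\alpha(\cdot)v^*=\alpha'$. For representations $\alpha$ over $B$ and $\beta$ over $B'$, set
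\[
\langle\alpha,\beta\rangle=[(\alpha\otimes\beta)(P)]\in K_0(B\otimes_{\max}B').
\]
This depends only on the equivalence classes, and is additive over direct sums in each variable.

Put $E_j\alpha=\alpha(e_j\,\cdot\,)$ and $T_j\alpha=(\id_{M_8}\otimes\alpha)\circ\sigma_j$. Lemma \ref{lem:P} gives
\begin{equation}\label{eq:calculus}
(E_j\alpha\otimes\beta)(P)=(\alpha\otimes E_j\beta)(P),\qquad(T_j\alpha\otimes T_j\beta)(P)=p_8\otimes(\alpha\otimes\beta)(P).
\end{equation}

Let $\mathcal A_r$ be the space of functions $a\colon\bN^r\to\bR$ with $\sum_n8^{|n|}|a(n)|<\infty$. Let $\N$ be a II$_1$ factor and let $a\in\mathcal A_r$ be non-negative. For large $k$ there is a normal $^*$-homomorphism $\alpha_a\colon\Pi_r\to M_k(\N)$ which sends the minimal projections of $\B(H_n)$ to projections on which $\Tr\otimes\tau$ takes the value $a(n)$. Any two such maps are equivalent: choose a partial isometry for each summand, and add these in the strong topology.

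We use the same symbol for the restriction of $\alpha_a$ to $L_r$. Comparing traces of minimal projections gives equivalences
\begin{equation}\label{eq:alpha}
\alpha_{a+b}\sim\alpha_a\oplus\alpha_b,\qquad\alpha_{E_ja}\sim E_j\alpha_a,\qquad\alpha_{T_ja}\sim T_j\alpha_a .
\end{equation}

\subsection{Multiplicities in an ultraproduct}
An element of $(\bR^{\bN^r})^\omega$ is represented by a family $(f_i)_i$ of functions on $\bN^r$. An equality or inequality between two such elements means that, for $\omega$-many $i$, it holds at \emph{every} point of $\bN^r$. This uniformity is the point of the next proposition.

\begin{prop}\label{prop:Phi}
Let $\N$ be a II$_1$ factor and let $\phi\colon\N\to\prod_\omega\M_i$ be a unital $^*$-homomorphism into an ultraproduct of finite factors. Then there is a $\mathbb Q$-linear map
\[
\Phi\colon\ell^\infty(\bN^r,\bR)\to(\bR^{\bN^r})^\omega
\]
with the following properties:
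\begin{enumerate}[(i)]
\item $\Phi(f)\geq0$ whenever $f\geq0$;
\item $\Phi$ commutes with $S_j$, $T_j$ and $E_j$ for every $j$;
\item $\Phi(f)(0)=\phi_*(f(0))$.
\end{enumerate}
In particular, $\Phi$ sends the constant function $x$ to the constant function $\phi_*(x)$.
\end{prop}

\begin{proof}
Put $B_i=\prod_{n\in\bN^r}(\M_i\otimes\B(H_n))$. Each $B_i$ contains commuting unital copies of $\M_i$ and $\Pi_r$. So $\phi$ induces a unital $^*$-homomorphism
\[
\N\otimes_{\max}\Pi_r\to\textstyle\prod_\omega B_i .
\]
Given a projection in a matrix algebra over $\N\otimes_{\max}\Pi_r$, lift its image to projections $q_i=(q_{i,n})_n$ over $B_i$. Associate to it the family of functions $n\mapsto(\Tr\otimes\tau\otimes\Tr)(q_{i,n})$. Equivalent projections over $B_i$ give the same function. We therefore obtain an additive map
\[
D\colon K_0(\N\otimes_{\max}\Pi_r)\to(\bR^{\bN^r})^\omega,
\]
which is non-negative on classes of projections.

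Let $\iota\colon L_r\to\Pi_r$ be the inclusion. For non-negative $a\in\mathcal A_r$, define $m(a)=D\langle\alpha_a,\iota\rangle$. By \eqref{eq:alpha}, $m$ extends to an additive map on $\mathcal A_r$. This map is $\mathbb Q$-linear and positive. Lemma \ref{lem:P}(iii) shows that $m(a)(0)=\phi_*(a(0))$.

Fix $a\geq0$, and let $(q_i)_i$ lift the image of $q=(\alpha_a\otimes\iota)(P)$. By \eqref{eq:calculus}, $(E_j\alpha_a\otimes\iota)(P)=q(1\otimes e_j)$. Hence $m(E_ja)=E_jm(a)$.

Next, $T_j\alpha_a$ vanishes on $e_j$. So the projection $q'=(T_j\alpha_a\otimes\iota)(P)$ lies under $1\otimes(1-e_j)$. When $\sigma_j$ is used to identify $(1-e_j)\Pi_r$ with $M_8\otimes\Pi_r$, the map $(1-e_j)\iota$ becomes $T_j\iota$. By \eqref{eq:calculus}, $q'$ then becomes $p_8\otimes q$. Its image thus has a lift which is $0$ in the summands with $n_j=0$, and is $p_8\otimes q_{i,n}$ in the summand $n+1_j$. As $p_8$ has rank one, $m(T_ja)=T_jm(a)$.

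By additivity these two identities hold for all $a\in\mathcal A_r$. Now \eqref{eq:toeplitz} gives $m(a)=E_jm(a)+T_jm(S_ja)$, and applying $S_j$ yields $S_jm(a)=m(S_ja)$.

Finally, let $w(n)=16^{-|n|}$, so that $wf\in\mathcal A_r$ for every bounded $f$. Define $\Phi(f)=w^{-1}m(wf)$. Multiplication by $w$ commutes with each of $S_j$, $T_j$ and $E_j$ up to a rational scalar, so (i)--(iii) follow. For the last assertion, a function is constant exactly when it is fixed by every $S_j$.
\end{proof}

\section{Traces forced by approximate relations}\label{sec:force}

\subsection{Outline of the proof of Theorem \ref{thmB}}
An effective convex set is cut out by infinitely many inequalities, whereas a single approximate morphism can be expected to respect only finitely many relations. We encode all the inequalities in finitely many relations between bounded functions on the configuration space of a counter machine. One function marks the run. A second evaluates the $\ell_j$, one binary digit at a time. Proposition \ref{prop:Phi} carries these relations across an approximate morphism with no error.

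In the other direction, finitely many norm inequalities define a universal $C^*$-algebra. The linear inequalities which hold strictly on its tracial states can be enumerated.

\subsection{Effective constraints are forced}
\begin{proof}[Proof of Theorem \ref{thmB}, (ii)$\Rightarrow$(i)]
We may assume that $C$ is itself effective and contains $\theta$. Let $(\ell_j)_j$ be as in \eqref{eq:effective}. For $x\in\bR^k$, write $\hat x=(1,x)\in\bR^{k+1}$.

Using binary expansions of the coefficients of $\ell_j$, we can compute an integer $m_j\geq1$ and vectors $\eta_{j,1},\dots,\eta_{j,m_j}\in\{-1,0,1\}^{k+1}$ with
\begin{equation}\label{eq:digits}
2^{-m_j}\ell_j(x)=\sum_{l=1}^{m_j}2^{-l}\,\eta_{j,l}\cdot\hat x .
\end{equation}
Call the elements of $\{-1,0,1\}^{k+1}$ \emph{digits}, and add two further letters, \textsf{start} and \textsf{stop}. Choose a counter machine whose run spells the concatenation over $j$ of the words
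\[
\textsf{start}\ \ \eta_{j,1}\ \cdots\ \eta_{j,m_j}\ \ \textsf{stop}.
\]
A configuration inherits the label of its state. Consider the following conditions on a vector $x\in\bR^k$ and functions $u,v\colon\Omega\to\bR$:
\begin{align}
&u(c_0)=1,\quad u\leq u^+;\label{eq:sys1}\\
&v(c)=\begin{cases}
0,&\text{if $c$ is labelled \textsf{stop}},\\
\tfrac12\big(\eta\cdot\hat x+v^+(c)\big),&\text{if $c$ is labelled by a digit $\eta$},\\
v^+(c),&\text{otherwise};
\end{cases}\label{eq:sys2}\\
&v(c)\geq(k+1)(u(c)-1),\quad\text{if $c$ is labelled \textsf{start}}.\label{eq:sys3}
\end{align}

\emph{Every solution has $\ell_j(x)\geq0$ for all $j$.} By \eqref{eq:sys1}, $u\geq1$ along the run. Let $c$ be the configuration at which the run meets \textsf{start} for the $j$th time. Then $v(c)\geq0$ by \eqref{eq:sys3}. On the other hand, following \eqref{eq:sys2} through the finitely many steps up to the next \textsf{stop} gives $v(c)=2^{-m_j}\ell_j(x)$, by \eqref{eq:digits}.

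\emph{There is a solution with $x=\theta$ and $u,v$ bounded.} Let $u$ be the indicator function of the set of configurations in the run. For any $c\in\Omega$, let $\eta_1,\eta_2,\dots$ be the digits met along $c,c^+,c^{++},\dots$ before the first \textsf{stop}. This sequence may be empty, finite or infinite. Put
\[
v(c)=\sum_l2^{-l}\,\eta_l\cdot\hat\theta .
\]
Then $|v|\leq k+1$, and \eqref{eq:sys1} and \eqref{eq:sys2} hold. Off the run, \eqref{eq:sys3} follows from the bound on $v$. On the run it says that $\ell_j(\theta)\geq0$ for some $j$, which is true. Fix this solution $(\theta,u,v)$.

Suppose now that (i) fails. Then for each $i=(G,\delta)$ with $p_1,\dots,p_k\in G$ and $\delta<1/4$, there is an $i$-approximate morphism $\phi_i$ such that
\[
x_i=(\dim_{\phi_i}(p_1),\dots,\dim_{\phi_i}(p_k))\in[0,1]^k\setminus C.
\]
Let $\phi$ be the limit of the $\phi_i$, and let $\Phi$ be given by Proposition \ref{prop:Phi}. Apply $\Phi$ to each of the components $u_q$ and $v_q$, and choose representing families of functions $u_i,v_i\colon\Omega\to\bR$.

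By \eqref{eq:successor}, apart from the condition $u(c_0)=1$, the system \eqref{eq:sys1}--\eqref{eq:sys3} consists of finitely many equalities and inequalities between functions on $\bN^r$. Each of these functions is a rational linear combination of the constant functions $1,\theta_1,\dots,\theta_k$, the components of $u$ and $v$, and their images under the $S_j$, $T_j$ and $E_j$. So $\Phi$ preserves all these relations. By \eqref{eq:limit}, it replaces the constants $\theta$ by $(x_i)_i$. It preserves the condition $u(c_0)=1$ by Proposition \ref{prop:Phi}(iii).

Hence $(x_i,u_i,v_i)$ is a solution for $\omega$-many $i$. For these $i$ we get $x_i\in C$, a contradiction.
\end{proof}

\subsection{Forced constraints are effective}
The following lemma is the usual tracial moment relaxation; compare \cite{KS}. A \emph{rational system} consists of finitely many inequalities $\|f_l\|\leq c_l$, where the $c_l\geq0$ are rational and the $f_l$ are polynomials over $\mathbb Q[i]$ in finitely many non-commuting self-adjoint variables. We require the system to bound every variable in norm by some integer $K\geq1$. It then has a universal unital $C^*$-algebra, provided it has a solution.

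\begin{lem}\label{lem:moment}
Let $B$ be the universal unital $C^*$-algebra of a rational system, among whose variables are $Q_1,\dots,Q_k$, which the system forces to be projections. Then
\[
C_B=\{(\rho(Q_1),\dots,\rho(Q_k)):\rho\text{ is a tracial state on }B\}
\]
is an effective convex set.
\end{lem}

\begin{proof}
For $n\geq1$, let $\Sigma_n$ be the set of hermitian linear functionals $\rho$ on the polynomials of degree at most $n$ such that $\rho(1)=1$, $|\rho(y)|\leq K^{\deg y}$ for monomials $y$, and
\[
\rho(fg)=\rho(gf),\qquad\rho(g^*g)\geq0,\qquad\rho\big(g^*(c_l^2-f_l^*f_l)g\big)\geq0,
\]
whenever these expressions have degree at most $n$. Tracial states on $B$ restrict to elements of $\Sigma_n$.

Conversely, any sequence $\rho_n\in\Sigma_n$ has a pointwise cluster point. This is a positive tracial functional on all polynomials. In its GNS representation the variables act as bounded operators which satisfy the system. So it defines a tracial state on $B$.

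Let $\ell$ be an affine function with integer coefficients. It follows that $\ell$ is strictly positive on $C_B$ if and only if, for some $n$, we have $\rho(\ell(Q_1,\dots,Q_k))>0$ for all $\rho\in\Sigma_n$. For given $n$ and $\ell$, this is a first order statement about the real field with rational parameters, so it is decidable by Tarski's theorem (\cite{Tarski}). Hence the functions $\ell$ which are strictly positive on $C_B$ can be computably enumerated.

As $C_B$ is compact and convex, every point outside it is strictly separated from it by such a function. So this enumeration satisfies \eqref{eq:effective}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}, (i)$\Rightarrow$(ii)]
Choose $(G,\delta)$ witnessing (i), with $p_1,\dots,p_k\in G$ and $\delta<1/4$. Let $1,y_1,\dots,y_m$ be a self-adjoint basis of a finite dimensional $^*$-closed subspace of $\N$ containing $1$, $G$ and all products of two elements of $G$.

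Any self-adjoint elements $Y_1,\dots,Y_m$ of a finite factor $\M$ determine a unital, linear, $^*$-preserving map on this subspace by $y_l\mapsto Y_l$. Extend it to such a map $\phi_Y\colon\N\to\M$. Given also projections $Q_1,\dots,Q_k\in\M$, consider the conditions \eqref{eq:approx} for $\phi_Y$, together with
\[
\|\phi_Y(p_s)-Q_s\|<1/4,\qquad1\leq s\leq k.
\]
These are finitely many strict norm inequalities for polynomials in $(Y,Q)$. They hold at $(y,p)$, and they imply that $\dim_{\phi_Y}(p_s)=\tau(Q_s)$.

Impose an integer bound on the variables, together with the relations $\|Q_s^2-Q_s\|\leq0$. On bounded tuples, polynomials are uniformly approximated by polynomials over $\mathbb Q[i]$. So there is a rational system which is satisfied by $(y,p)$ and implies all of the strict inequalities above. Let $B$ be its universal algebra. Then $\theta\in C_B$, and $C_B$ is effective by Lemma \ref{lem:moment}.

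An extreme tracial state $\rho$ on $B$ generates a finite factor. The images of the variables give a $(G,\delta)$-approximate morphism into that factor, so $(\rho(Q_s))_s\in C$. Since $C$ is closed and convex, the Krein--Milman theorem gives $C_B\subset C$.
\end{proof}

\section{Tensor products of II$_1$ factors}\label{sec:tensor}

In this section $r=1$, and we drop the subscripts on $S$, $T$ and $E$. Let $\M$ and $\N$ be II$_1$ factors. For non-negative $a,b\in\mathcal A_1$, let $\alpha_a$ and $\beta_b$ be the associated representations over $\M$ and $\N$. Write $\langle a,b\rangle$ for the image of $\langle\alpha_a,\beta_b\rangle$ in $K_0(\M\otimes_{\min}\N)$. This extends to a biadditive pairing on $\mathcal A_1$.

\begin{lem}\label{lem:spatial}
For $a,b\in\mathcal A_1$ and any bounded function $d\colon\bN\to\bN$,
\[
\langle a,b\rangle=a(0)\times b(0)+\langle Sa,Sb\rangle\qquad\text{and}\qquad\langle da,b\rangle=\langle a,db\rangle.
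\]
\end{lem}

\begin{proof}
We may assume $a,b\geq0$. Write $a=Ea+TSa$ and $b=Eb+TSb$. By \eqref{eq:calculus} and \eqref{eq:alpha}, the cross terms vanish and $\langle TSa,TSb\rangle=\langle Sa,Sb\rangle$. Since $(e\otimes e)P=e\otimes e$, we also have $\langle Ea,Eb\rangle=a(0)\times b(0)$. This proves the first identity.

For the second it suffices to take $d$ to be the indicator function of a set $J\subset\bN$. Let $q=(\alpha_a\otimes\beta_b)(P)$, regarded as an element of the spatial tensor product. By \eqref{eq:central},
\[
(\alpha_a(e^{(n)})\otimes1)q=(1\otimes\beta_b(e^{(n)}))q,\qquad n\in\bN.
\]
The spatial tensor product embeds in the von Neumann tensor product. Summing over $n\in J$ in the strong topology there, and using normality of $\alpha_a$ and $\beta_b$ on $\Pi$, gives
\[
(\alpha_a(d)\otimes1)q=(1\otimes\beta_b(d))q,
\]
where $d$ is viewed as a central projection in $\Pi$. The two sides represent $\langle da,b\rangle$ and $\langle a,db\rangle$.
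\end{proof}

\begin{proof}[Proof of Theorem \ref{thmD}]
For bounded $f,g\colon\bN\to\bR$, set $[f,g]=\langle wf,wg\rangle$, where $w(n)=16^{-n}$. Biadditivity allows rational scalars to be moved from one variable to the other. So Lemma \ref{lem:spatial} gives
\begin{equation}\label{eq:green}
f(0)\times g(0)=[f,g]-[\tfrac1{256}Sf,Sg]=[f,g]-[Sf,\tfrac1{256}Sg].
\end{equation}

By additivity we may assume $0\leq x<1$. Write $x=\sum_{n\geq0}d(n)256^{-n}$ with $d(n)\in\{0,\dots,255\}$, and put
\[
h(n)=\sum_{l\geq0}d(n+l)256^{-l}.
\]
Then $h$ is bounded, $h(0)=x$, and $h-\frac1{256}Sh=d$. Taking $f=h$ and $g$ the constant function $y$ in \eqref{eq:green} gives $x\times y=[d,y]$. Taking $f=1$ and $g=yh$ gives $1\times xy=[1,yd]$. These are equal by Lemma \ref{lem:spatial}, which proves the first statement.

Now suppose that $x\times1=1\times x$ in $K_0(\M\otimes_{\max}\N)$, where again $0\leq x<1$. A unital $^*$-homomorphism $\phi\colon\M\to\prod_\omega\M_i$ induces a $^*$-homomorphism
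\[
\M\otimes_{\max}\N\to\textstyle\prod_\omega(\M_i\mathbin{\overline\otimes}\N).
\]
Taking dimensions of the two classes gives $\phi_*(x)=x$. By \eqref{eq:limit}, sufficiently good approximate morphisms on $\M$ therefore preserve exactly the trace of a projection of trace $x$. Hence $x$ is computable, by Corollary \ref{corC}.
\end{proof}

\begin{cor}\label{cor:cp}
Let $p$ be any projection in a II$_1$ factor $\N$. Then $\dim_\phi(p)=\tau(p)$ for all sufficiently good completely positive approximate morphisms $\phi$ on $\N$.
\end{cor}

\begin{proof}
Otherwise there are completely positive approximate morphisms $\phi_i\colon\N\to\M_i$ whose limit $\phi$ has $\phi_*(\tau(p))\neq\tau(p)$. The unital completely positive maps $\phi_i\otimes\id$ induce a contraction
\[
\N\otimes_{\min}\N\to\textstyle\prod_\omega(\M_i\mathbin{\overline\otimes}\N).
\]
It is multiplicative on elementary tensors, so it is a $^*$-homomorphism. It sends the classes of $p\otimes1$ and $1\otimes p$ to classes of dimension $\phi_*(\tau(p))$ and $\tau(p)$ respectively. This contradicts Theorem \ref{thmD}.
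\end{proof}

\section{Uniqueness theorems}\label{sec:unique}

It remains to feed Corollaries \ref{corC} and \ref{cor:cp} into the Hua--White theorem. We use the following observation in both directions. A projection $p\in M_k(A)$ is equivalent in $M_k(\N)$ to $1_k\otimes q$, where $q\in\N$ is a projection with $\tau(q)=\tau_*([p])/k$. As the computable reals form a field, condition (ii) of Theorem \ref{thmA} says exactly that every such $q$ has computable trace.

\begin{proof}[Proof of Theorem \ref{thmA}]
We prove (ii)$\Rightarrow$(i) and the statement about completely positive maps together. For the latter, all approximate morphisms in this part of the proof are to be taken completely positive.

Choose projections $p_j\in M_{k_j}(A)$, for $j\in\bN$, whose classes generate $K_0(A)$. Choose projections $q_j\in\N$ and partial isometries $v_j\in M_{k_j}(\N)$ from $p_j$ to $1_{k_j}\otimes q_j$. By Corollary \ref{corC} or Corollary \ref{cor:cp}, there are pairs $(G_j,\delta_j)$ such that $\dim_\phi(q_j)=\tau(q_j)$ for every $(G_j,\delta_j)$-approximate morphism $\phi$.

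There is a separable unital $C^*$-subalgebra $D\subset\N$ containing $A$, the sets $G_j$, the $q_j$ and the entries of the $v_j$, with two further properties:
\begin{enumerate}[(a)]
\item for each $a\in A$, the scalar $\tau(a)1$ is in the closed convex hull of the conjugates of $a$ by unitaries of $D$;
\item the inclusion induces the zero map $K_0(A;\bZ/n\bZ)\to K_0(D;\bZ/n\bZ)$ for every $n\geq2$.
\end{enumerate}
For (a), apply Dixmier's averaging theorem in $\N$ to a countable dense subset of $A$. For (b), note that $K_0(\N;\bZ/n\bZ)=0$, since $K_0(\N)$ is divisible and $K_1(\N)=0$. The groups $K_0(A;\bZ/n\bZ)$ are countable, so by continuity of $K$-theory they already map to zero in a separable subalgebra.

Suppose that (i) fails for some $F$ and $\epsilon$. Choose increasing finite sets $G_n'$ whose union is a dense unital $\mathbb Q[i]$-$^*$-subalgebra of $D$ containing $F$, the $q_j$ and all the $G_j$. For each $n\geq1$ there are $(G_n',1/n)$-approximate morphisms $\phi_n,\psi_n\colon\N\to\M_n$ for which no unitary as in (i) exists. Along a free ultrafilter on $\bN$, they induce unital $^*$-homomorphisms $\phi,\psi\colon D\to\prod_\omega\M_n$.

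The restrictions of $\phi$ and $\psi$ to $A$ are nuclear, as $A$ is. By (a) and faithfulness of $\tau$, they are full and both induce the trace $\tau|_A$. By (b), both vanish on $K_0(A;\bZ/n\bZ)$ for all $n\geq2$.

For fixed $j$ and all large $n$, we have $\dim_{\phi_n}(q_j)=\tau(q_j)=\dim_{\psi_n}(q_j)$. So $\phi(q_j)$ and $\psi(q_j)$ are equivalent. As the $v_j$ have entries in $D$, the two restrictions agree on $K_0(A)$.

By the Hua--White theorem they are unitarily equivalent. Lifting the unitary contradicts the choice of $\phi_n$ and $\psi_n$ for $\omega$-many $n$.

Conversely, suppose that (i) holds and (ii) fails. Take $p\in M_k(A)$ and $q\in\N$ as above, with $\tau(q)$ not computable. By Corollary \ref{corC}, for each $i=(G,\delta)$ in a tail there is an $i$-approximate morphism $\phi_i\colon\N\to\M_i$ with $\dim_{\phi_i}(q)\neq\tau(q)$. Regard $\phi_i$ as taking values in $\M_i\mathbin{\overline\otimes}\N$, and put $\psi_i(x)=1\otimes x$. The limits $\phi$ and $\psi$ satisfy
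\[
\phi_*(\tau(q))\neq\tau(q)=\psi_*(\tau(q)).
\]
So $\phi(p)$ and $\psi(p)$ have different classes in $K_0$.

On the other hand, apply (i) with $F$ the set of entries of $p$ and $\epsilon=1/(2k^2)$. This gives a unitary $u$ in the ultraproduct with
\[
\|(1_k\otimes u)\phi(p)(1_k\otimes u)^*-\psi(p)\|\leq1/2 .
\]
Hence $\phi(p)$ and $\psi(p)$ are equivalent, which is a contradiction.
\end{proof}

\end{document}
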